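# Symmetry and holomorphic $L^p$-type for connected Lie groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all connected Lie groups $G$ for which $L^1(G)$ is symmetric. The criterion is a linear-algebraic condition on derivations of the Lie algebra, together with an integrality condition if $G$ is not simply connected. It extends Poguntke's classification of the symmetric exponential groups. We then show that symmetry is the only obstruction to holomorphic $L^p$-type, up to a direct factor of polynomial growth: for $p\ne2$, the group $G$ is non-symmetric if and only if some product $G\times U(n)\times\mathbb R$ carries a sub-Laplacian of holomorphic $L^p$-type. No assumption on the closedness of orbits or on the type of $G$ is needed. We also exhibit a solvable Lie group which is $*$-regular but not symmetric.

## 1. Introduction

Let $G$ be a connected Lie group with a left Haar measure and left regular representation $\lambda$. We identify $h\in L^1(G)$ with the convolution operator $\lambda(h)$, and $X\in\mathfrak g$ with the right-invariant vector field $d\lambda(X)$. The norm, spectrum and spectral radius of an operator $T$ on $L^p$ are written $\|T\|_{p\to p}$, $\sigma_p(T)$ and $r_p(T)$.

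A *sub-Laplacian* is an operator $L=-\sum X_j^2$, where the $X_j$ generate $\mathfrak g$. It is a *Laplacian* if they span $\mathfrak g$. As in [LM, LMS], $L$ is of *holomorphic $L^p$-type* if some non-isolated point of $\sigma_2(L)$ has a complex neighbourhood with the following property: every continuous function $F$ vanishing at infinity for which $F(L)$ is bounded on $L^p$ extends holomorphically to this neighbourhood.

The group is *symmetric*, or Hermitian, if every $h=h^*\in L^1(G)$ has real spectrum. This excludes holomorphic type. Indeed, $e^{-L}$ is such an $h$, so $e^{-x}(e^{-x}-e^{-z})^{-1}$ is a multiplier whenever $0<|\operatorname{Im}z|<\pi$. The search for groups with sub-Laplacians of holomorphic type therefore starts with an older question: which connected Lie groups are symmetric?

Symmetric groups are amenable. For connected groups this is due to Jenkins and Palmer (see [Pa]), and in general to Samei and Wiersma [SW]. Nilpotent Lie groups are symmetric [P1], as are compactly generated groups of polynomial growth [L1, Lo] and semi-direct compact extensions of symmetric groups [LP]. The discrete case is settled in [O]. The result closest to ours is Poguntke's theorem [P2] that an exponential group is non-symmetric exactly when some coadjoint orbit satisfies Boidol's condition (B) of [B1].

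The first solvable example of holomorphic type was found by Christ and Müller [CM]. In [LM, HLM], holomorphic type was deduced from (B) under a closedness assumption on the orbit. Ludwig, Müller and Souaifi [LMS] took up the problem for general connected groups. They proved that all sub-Laplacians on a non-amenable connected Lie group are of holomorphic $L^p$-type for $p\neq2$, and they treated compact extensions of the groups of [HLM].

Let us describe our criterion. Denote by $\mathfrak r$ the radical and by $\mathfrak n$ the nilradical of $\mathfrak g$. For $A\in\mathfrak r$, let $D_A$ be the derivation obtained from $\operatorname{ad}A$ by deleting the imaginary parts of its eigenvalues. Thus $D_A=\operatorname{ad}A-i\operatorname{Im}z$ on the generalized eigenspace of $z$ in $\mathfrak g_{\mathbb C}$. Put
$$\mathfrak d=\{D_A+\operatorname{ad}Z:\ A\in\mathfrak r,\ Z\in\mathfrak n\}.$$
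Every $D\in\mathfrak d$ has real eigenvalues and maps $\mathfrak g$ into $\mathfrak n$. Let $\mathfrak n_D^+$ and $\mathfrak n_D^-$ be the sums of its generalized eigenspaces for positive and for negative eigenvalues. Call $f\in\mathfrak n^*$ *integral* if $f(Z)\in2\pi\mathbb Z$ for all $Z\in\mathfrak n$ with $\exp Z=1$ in $G$. Our condition is:

> **(B\*)** There are $D\in\mathfrak d$ and an integral $f\in\mathfrak n^*$ such that $f(D\mathfrak g)=0$ and $f([\mathfrak n_D^+,\mathfrak n_D^-])\ne0$.

In Section 3 we attach an exponential weight to each simple $L^1(G)$-module, and show that the weight can be conjugated away when (B\*) fails. In Section 4 we use (B\*) to construct self-adjoint operators whose $L^p$-spectrum is not real. This gives:

**Theorem 1.1.** *Let $G$ be a connected Lie group and let $1\le p<\infty$, $p\ne2$. The following are equivalent.*

1. *$G$ is symmetric.*
2. *$\sigma_p(h)\subset\mathbb R$ for every $h=h^*\in C_c^\infty(G)$.*
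3. *$\mathfrak g/\mathfrak r$ is compact and* (B\*) *does not hold.*

The non-real spectrum found in Section 4 is stable under perturbation. In Section 5 we use this to pass to Laplacians.

**Theorem 1.2.** *Let $G$ be a connected Lie group and let $1\le p<\infty$, $p\ne2$. Then $G$ is non-symmetric if and only if, for some $n$, the group $G\times U(n)\times\mathbb R$ carries a sub-Laplacian of holomorphic $L^p$-type. It can then be chosen to be a Laplacian.*

A group is *$*$-regular* if every closed ideal of $C^*(G)$ is the closure of its intersection with $L^1(G)$. For exponential groups this is equivalent to symmetry [B1, P2]. Section 6 shows that the equivalence fails in general.

**Theorem 1.3.** *There is a simply connected solvable Lie group of dimension $10$ which is $*$-regular but not symmetric.*

**Remarks.**

**(a)** A simply connected group is symmetric if and only if $\mathfrak g/\mathfrak r$ is compact and $[\mathfrak n_D^+,\mathfrak n_D^-]\subset D\mathfrak g$ for all $D\in\mathfrak d$.

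**(b)** By condition 3, a direct product of two symmetric connected Lie groups is symmetric. By condition 2 with $p=1$, a connected Lie group which is quasi-Hermitian in the sense of [SW] is Hermitian.

**(c)** The Laplacian in Theorem 1.2 may depend on $p$. We do not decide whether the factor $U(n)\times\mathbb R$ can be omitted, nor on which groups *every* sub-Laplacian is of holomorphic type.

**(d)** The reduction to weighted algebras by rank one projections is an idea of Poguntke [P2], although we do not use his theorem. He studied symmetric non-exponential solvable groups in [P4]. We have not compared our criterion with that paper, and for solvable groups Theorems 1.1 and 1.3 may overlap with it.

Convolution is written as juxtaposition, $\delta_g$ is the point mass at $g$, and $\|h\|_*$ is the $C^*$-norm.

## 2. Preliminaries

### 2.1. Known results

Besides Kirillov theory [CG, Br] and the structure theory of algebraic groups [Ch], we use the following.

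**(F1)** On a compactly generated group of polynomial growth, the spectral radius of any $h\in L^1$ is at most $\|h\|_*$ [Lo].

**(F2)** If $\rho$ is an irreducible unitary representation of a connected Lie group, then $\rho(C^*(G))$ has a smallest non-zero closed ideal. This ideal is either finite-dimensional or the tensor product of the compact operators with a noncommutative torus [P3]. In particular, it contains a non-zero projection.

**(F3)** (Transference; [CW], [LMS, Section 3].) If $G$ is amenable and $\tau$ is an isometric representation on a Hilbert space valued $L^p$-space, then $\|\tau(h)\|\le C\|h\|_{p\to p}$. If $G_0$ is a closed normal amenable subgroup of any $G$, then passing to $G/G_0$ does not increase $L^p$ convolution norms of measures. Moreover, $\|(\operatorname{ind}_{G_0}^G\chi)(T)\|_{p\to p}\le\|T\|_{p\to p}$ for $T\in C_r^*(G)$ and every unitary character $\chi$ of $G_0$.

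### 2.2. The algebraic hull

From here through Section 4.3, $\mathfrak g/\mathfrak r$ is compact. Let $\tilde G$ be the universal cover of $G$ and $N=\exp\mathfrak n\subset\tilde G$.

By Ado's theorem we may regard $\mathfrak g$ as a matrix algebra in which $\mathfrak n$ consists of nilpotent matrices. Let $\bar{\mathfrak g}$ be its algebraic hull and $\bar G$ the corresponding connected linear group. Then $[\bar{\mathfrak g},\bar{\mathfrak g}]=[\mathfrak g,\mathfrak g]$, and the radical of $\bar{\mathfrak g}$ is central modulo $\mathfrak n$. The group $\bar G$ acts on $\tilde G$, and on measures, by automorphisms $\alpha_\gamma$. The natural map $\tilde G\to\bar G$ is injective on $N$, and we suppress it from the notation.

We have $\bar G=K\ltimes S$, where $K$ is compact and connected, and $S\supset N$ is connected and triangular over $\mathbb R$. Hence
$$\bar G/N=K\times W,$$
where $W=S/N$ is a vector space. We write $\operatorname{pr}$ for the projections of $\bar G$, $\tilde G$ and $\bar{\mathfrak g}$ to $W$, and regard functions on $W$ as functions on these.

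The real Jordan decomposition writes $Y\in\bar{\mathfrak g}$ as a commuting sum $Y_e+Y_s$, with $\exp\mathbb RY_e$ relatively compact and $Y_s\in\mathfrak s$. Since $D_A=\operatorname{ad}A_s$ and $\operatorname{pr}\mathfrak g=\operatorname{pr}\mathfrak r$,
$$\mathfrak d=\{\operatorname{ad}B|_{\mathfrak g}:\ B\in\mathfrak s,\ \operatorname{pr}B\in\operatorname{pr}\mathfrak g\}.\tag{2.1}$$

Fix $f\in\mathfrak n^*$, with Kirillov representation $(\pi,\mathcal H)$. Stabilizers of $f$ are denoted $\bar G(f)$, $\mathfrak g(f)$, $\mathfrak s(f)$ and so on. Put $\gamma\pi=\pi\circ\alpha_\gamma^{-1}$. The stabilizer of the class of $\pi$ is $M=\bar G(f)N$. As $\bar G(f)$ is closed under Jordan decomposition,
$$M/N=K_0\times W_0,\qquad K_0\subset K\text{ closed},\quad W_0=\operatorname{pr}\mathfrak s(f).$$

Algebraic orbits are locally closed, and the Kirillov map is a homeomorphism. So $\Omega=\bar G\pi$ is locally closed in $\hat N$, and homeomorphic to $K/K_0\times W/W_0$. The normal subgroup $H=S(f)N$ acts trivially on $\Omega$, and $\bar G/H$ acts properly.

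Give $\Omega$ an invariant Riemannian metric, and let $\Omega(\eta)$ be the closed ball of radius $\eta$ about $\pi$. This ball is closed in $\hat N$, because its preimage in $\mathfrak n^*$ is obtained by applying a compact subset of $\bar G$ to the closed orbit $Nf$.

For $m\in M$ let $U_m$ be a unitary operator with $U_m\pi(n)U_m^{-1}=\pi(mnm^{-1})$. On $S(f)$ we can be explicit. Choose a complete flag $(\mathfrak n_j)$ of $\mathfrak s$-ideals in $\mathfrak n$. Its Vergne polarization $\mathfrak p$ is $S(f)$-invariant. Realize $\pi$ as $\operatorname{ind}_P^N\chi_f$ with $P=\exp\mathfrak p$, and put
$$U_s\xi(n)=(\det\operatorname{Ad}s|_{\mathfrak n/\mathfrak p})^{-1/2}\,\xi(s^{-1}ns),\qquad s\in S(f).\tag{2.2}$$
For $s\in H$ and $m\in M$, Schur's lemma defines a scalar $c(s,m)$ by
$$U_m^{-1}U_sU_mU_s^{-1}=c(s,m)\,\pi(m^{-1}sms^{-1}).\tag{2.3}$$

**Lemma 2.1.** *The function $c$ is a continuous bicharacter of $W_0\times M/N$. It is trivial on $W_0\times K_0$, and*
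$$c(\exp B,\exp Y)=e^{-if([B,Y])},\qquad B\in\mathfrak s(f),\ Y\in\bar{\mathfrak g}(f).$$

*Proof.* The function $c$ is the commutator map of the Mackey extension of $M/N$ by the circle. It is a bicharacter because $H/N$ is central. It is trivial on $W_0\times K_0$ because $W_0$ is connected and $K_0$ has a discrete character group.

For the formula we may treat $Y_e$ and $Y_s$ separately. If $Y=Y_e$, the left side is $1$. Also $f([B,Y])=0$, since the bounded function $f(e^{t\operatorname{ad}Y}B-B)$ has the constant derivative $f([Y,B])$.

The operators (2.2) form a representation of $S(f)$, with $U_n=\chi_f(n)^{-1}\pi(n)$ for $n\in N(f)$. Hence $c(s,m)=\chi_f(m^{-1}sms^{-1})^{-1}$ on $S(f)\times S(f)$. Expanding to second order gives the formula for $Y=Y_s$. ∎

### 2.3. Rapidly decreasing functions

Let $\omega(n)=1+|n|$, where $|n|$ is a word length on $N$. Put
$$\mathcal S=\{b:\ \omega^lb\in L^2(N)\text{ for all }l\}.$$
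This is a dense $*$-subalgebra of $L^1(N)$, invariant under translations and automorphisms. For $V\subset\hat N$ put
$$\|b\|_V=\sup_{x\in V}\|x(b)\|,\qquad \mathcal S_V=\{b\in\mathcal S:\|b\|_V=0\},\qquad \mathcal B_V=L^1(N)/\overline{\mathcal S_V}.$$
The next lemma is a form of Dixmier's functional calculus [D1].

**Lemma 2.2.**

*(a) There is an integer $m$ with the following property. If $b=b^*\in\mathcal S$ and $\varphi$ is smooth with $\varphi(0)=0$, then $\varphi(b)\in\mathcal S$, and $\varphi\mapsto\varphi(b)\in L^1(N)$ is continuous in the local $C^m$ topology.*

*(b) $\mathcal S_V$ is dense in $\{b\in C^*(N):\|b\|_V=0\}$.*

*(c) The spectral radius of $b$ in $\mathcal B_V$ is at most $\|b\|_V$.*

*Proof.* (a) The function $u_t=e^{itb}-1\in\mathcal S$ satisfies $\dot u_t=ibu_t+ib$ and $\|u_t\|_2\le|t|\|b\|_2$. We have
$$|\omega^l(n)-\omega^l(y^{-1}n)|\le C\omega^l(y)\,\omega^{l-1}(y^{-1}n).$$
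Since $b$ is self-adjoint, it follows that $\frac d{dt}\|\omega^lu_t\|_2\le C(1+\|\omega^{l-1}u_t\|_2)$. Thus $\|\omega^lu_t\|_2=O(|t|^{l+1})$ for large $|t|$. Moreover $\|u\|_1\le C\|\omega^{l}u\|_2$ for some $l$ depending only on $N$. Now cut $\varphi$ off outside a neighbourhood of the spectrum of $b$, and use $\varphi(b)=\frac1{2\pi}\int\hat\varphi(t)u_t\,dt$.

(b) Approximate a self-adjoint element of the ideal within $\varepsilon$ by $b=b^*\in\mathcal S$. Then take $\varphi(b)$, where $\varphi=0$ on $[-2\varepsilon,2\varepsilon]$ and $|\varphi(t)-t|\le3\varepsilon$.

(c) Combine (b) with (F1). ∎

Put $\hat b(\gamma)=(\gamma\pi)(b)$ for $\gamma\in\bar G$. This is a norm continuous function with values in the compact operators, and
$$\hat b(\gamma m)=U_m^{-1}\hat b(\gamma)U_m,\qquad m\in M.\tag{2.4}$$
Let $\mathcal J$ be the ideal of $C^*(N)/\ker\Omega$ belonging to the open subset $\Omega$ of $\overline\Omega$. By the Stone–Weierstrass theorem [D2, 10.5], $\mathcal J$ consists of all such functions whose norm vanishes at infinity on $\Omega$. The proof of (b) shows that the elements of $\mathcal S$ which vanish on $\Omega$ outside a compact set have dense image in $\mathcal J$.

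### 2.4. Kernels of induced representations

Let $N'$ be the image of $N$ in $G$. The group $Q=G/N'$ has polynomial growth. Fix a locally bounded Borel section $q\mapsto\tilde q$ with $\tilde1=1$. Every $h\in L^1(G)$ disintegrates as
$$h=\int_Qh_q\,\delta_{\tilde q}\,dq,\qquad h_q\in L^1(N'),\qquad\|h\|_1=\int_Q\|h_q\|_1\,dq.$$

Let $\tau$ be an isometric representation of $N'$. On vector-valued $L^p(Q)$, the operator $(\operatorname{ind}\tau)(h)$ has a kernel whose norm at $(q,q')$ is $\|\tau(\alpha_{\tilde q}^{-1}h_{qq'^{-1}})\|$. For $\phi\in C_c(G)$ this kernel is bounded, and vanishes unless $qq'^{-1}$ lies in a compact symmetric set $Q_0$. Evaluating the kernel of a triple product at $(1,q^{-1})$, we obtain
$$\|\tau((\phi h\phi)_q)\|\le C_\phi\,\|1_{Q_0}\,(\operatorname{ind}\tau)(h)\,1_{Q_0q^{-1}}\|.\tag{2.5}$$

## 3. The symmetric case

In Sections 3.1–3.4 we take $G=\tilde G$. Then $Q$ is the product of a compact group and $\mathbb R^d$.

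Let $\mathcal E$ be an algebraically simple $L^1(G)$-module. As a quotient of $L^1(G)$ it is a Banach space, on which measures act contractively and $G$ acts strongly continuously. Let $r_{\mathcal E}$ denote the spectral radius on $\mathcal E$, and let $I$ be the annihilator of $\mathcal E$ in $L^1(N)$.

### 3.1. The orbit of a simple module

The use of nil algebras in the next proof follows Ludwig [L2].

**Proposition 3.1.** *There is $\pi\in\hat N$ with $I\cap\mathcal S=\mathcal S_{G\pi}$.*

*Proof.* If a $G$-invariant subspace $J\subset L^1(N)$ is not contained in $I$, then $J\mathcal E$ spans a dense subspace of $\mathcal E$. So a product of invariant subspaces lies in $I$ only if one of the factors does.

Let $\mathcal Z\subset\hat N$ be the hull of $I\cap\mathcal S$, and let $b=b^*\in\mathcal S_{\mathcal Z}$. Suppose that $\varphi$ vanishes near $0$, and choose $\psi$ with $\psi(0)=0$ and $\psi\varphi=\varphi$. There is $b'\in I\cap\mathcal S$ with $\|\psi(b)-b'\|_*<1$. By (F1), $1-\psi(b)+b'$ is invertible in the unitization of $L^1(N)$. Since
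$$\varphi(b)(1-\psi(b)+b')=\varphi(b)b'\in I,$$
we get $\varphi(b)\in I$. Lemma 2.2(a) now gives $b^{m+1}\in I$.

By polarization this holds for every $b\in\mathcal S_{\mathcal Z}$. By the Nagata–Higman theorem, an algebra in characteristic zero satisfying such an identity is nilpotent. Hence a power of $\mathcal S_{\mathcal Z}$ lies in $I$, and therefore $\mathcal S_{\mathcal Z}=I\cap\mathcal S$. In particular $\mathcal Z\ne\emptyset$.

Suppose that $\mathcal Z$ is the union of closed invariant sets $\mathcal Z_1$ and $\mathcal Z_2$. Then $\mathcal S_{\mathcal Z_1}\mathcal S_{\mathcal Z_2}\subset I$, so by Lemma 2.2(b) one of these sets is $\mathcal Z$. Thus every non-empty invariant open subset of $\mathcal Z$ is dense. As $\mathcal Z$ is a second countable Baire space, it has a dense orbit. ∎

We apply Section 2 to this $\pi$. Note that $\mathcal S_\Omega\subset I$.

### 3.2. A weight

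Take $b=b^*\in\mathcal S$ with $\pi(b)$ close to a rank one projection. Applying a suitable function to $b$, we obtain $e=e^*\in\mathcal S$ and $\eta>0$ such that $x(e)$ is a rank one projection for all $x\in\Omega(3\eta)$. Put $V=\Omega(\eta)$.

We calculate with symbols $b\delta_s$, where $b\in\mathcal B_V$ and $s\in H$, under the rules
$$b\delta_s\cdot b'\delta_{s'}=b\,\alpha_s(b')\,\delta_{ss'},\qquad (b\delta_s)^*=\alpha_s^{-1}(b^*)\delta_{s^{-1}},\qquad b\delta_{ns}=(b\delta_n)\delta_s\quad(n\in N).$$
Any norm of $b\delta_s$ means that norm of $b$. The same rules make sense over $\mathcal B_x$ for $x\in\Omega$, and over $\mathcal B_\Omega$ with arbitrary $s\in\bar G$.

For $t=\operatorname{pr}s\in W_0$ put $\mathcal C_t=e\,\mathcal B_V\delta_s\,e$. For $u\in\mathcal C_t$ put $r(u)=\lim\|u^n\|^{1/n}$.

**Lemma 3.2.**

*(a) Elements of $\mathcal C_t$ and $\mathcal C_{t'}$ commute up to a constant of modulus one.*

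*(b) There is a function $w$ on $W_0$ such that $\log w$ is a seminorm and*
$$r(u)\le w(t)\|u\|_V\le\|u\|,\qquad u\in\mathcal C_t.$$

*(c) If $B\in\mathfrak s(f)$ and $f([\mathfrak n^+_{\operatorname{ad}B},\mathfrak n^-_{\operatorname{ad}B}])=0$, then $w(\operatorname{pr}B)=1$.*

*Proof.* (a) At $x=\gamma\pi\in V$, represent $b\delta_s$ by $\hat b(\gamma)U_{\gamma^{-1}s\gamma}$. Elements of the spaces $\mathcal C_t$ are represented by multiples of $\hat e(\gamma)$, and these commute. By (2.3), the coefficients of $uu'$ and $u'u$ therefore agree at $x$ up to the factor $c(t,t')^{\pm1}$. This factor does not depend on $x$, because $\bar G$ acts trivially on $W_0$. This proves (a) for coefficients from $\mathcal S$, and the general case follows by density.

(b) For $x\in V$, the image of $\mathcal C_t$ over $\mathcal B_x$ is one-dimensional. Let $w_x(t)$ be the ratio of the quotient norm to $\|\cdot\|_x$ on this line. Since $\|uu'\|_x=\|u\|_x\|u'\|_x$, the function $w_x\ge1$ is submultiplicative and even. It is bounded near $0$, as the elements $e\delta_se$ show. So
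$$w(t)=\lim_n w_x(nt)^{1/n}\le w_x(t)$$
is the exponential of a seminorm.

Any two rank one projections in $\mathcal S/\mathcal S_x$ are equivalent. Hence changing $e$ changes $w_x$ by a bounded factor, and does not change $w$. Also $\alpha_\gamma$ maps $\mathcal B_x$ isometrically onto $\mathcal B_{\gamma x}$. Thus $w$ is independent of $x$, and the second inequality follows.

For the first, consider the commutative Banach algebra given by the $\ell^1$-sum of the $\mathcal C_{nt}$, $n\in\mathbb Z$. Choose a character $\chi$ with $|\chi(u)|=r(u)$. By Lemma 2.2(c), the restriction of $\chi$ to $\mathcal C_0$ extends to a $C^*$-subalgebra of $C(V)$. It is therefore evaluation at some $x\in V$.

Let $v\in\mathcal C_{nt}$ vanish at $x$, and choose $v'\in\mathcal C_{nt}$ which does not. Then $\chi(vv'^*)=0$ and $\chi(v'v'^*)\ne0$, so $\chi(v)=0$. Consequently
$$|\chi(u)|^n\le\|e\|_1^2\,w_x(nt)\,\|u\|_x^n,$$
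and we take $n$-th roots.

(c) The form $f$ vanishes on $\mathfrak n^\pm_{\operatorname{ad}B}$, and by hypothesis these spaces lie in $\mathfrak n(f)$. The subalgebra $\mathfrak i$ which they generate is an ideal of $\mathfrak n$, and $f(\mathfrak i)=0$. So $\mathcal B_\pi$ is a quotient of $L^1(N/\exp\mathfrak i)$.

The element $s=\exp B$ acts unipotently on $\mathfrak n/\mathfrak i$, so $\mathbb Z\ltimes_s(N/\exp\mathfrak i)$ is nilpotent. By (F1) and Lemma 2.2(b), an element $u\in\mathcal C_{\operatorname{pr}B}$ has spectral radius at most $\|u\|_\pi$ over $\mathcal B_\pi$. But this radius equals $w(\operatorname{pr}B)\|u\|_\pi$. ∎

Extend $\log w$ to a seminorm on $W$. It then defines a function on $Q$, and we put
$$\|h\|_w=\int_Qw(q)\,\|h_q\|_\Omega\,dq.$$
By Lemma 2.2(b) there is a self-adjoint $a\in e\,\mathcal S_{\Omega\setminus V}\,e$ with $\pi(a)\ne0$. It satisfies $ea=ae=a$ in $\mathcal B_\Omega$.

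**Proposition 3.3.** *There is a constant $C$ such that, for all $h\in L^1(G)$,*
$$\|aha\|_w\le C\|h\|_1,\qquad r_{\mathcal E}(aha)\le C\|aha\|_w.$$

*Proof.* Let $H'\subset H$ be the preimage of a lattice in $W_0$. Choose a compact set $\Sigma\ni1$ with $H'\Sigma=\{\gamma:\gamma\pi\in\Omega(2\eta)\}$. For $\kappa\in\Sigma$, the element $e_\kappa=\alpha_\kappa e$ is idempotent in $\mathcal B_V$. We claim that
$$e_\kappa=\sum_{i=1}^my_{\kappa,i}\,e\,z_{\kappa,i}\quad\text{in }\mathcal B_V,\tag{3.1}$$
with $m$ fixed and all coefficients in a fixed compact set.

Indeed, $e$ vanishes nowhere on the closed set $V$. So there is a finite sum $b=\sum y_iez_i$ with $\|b-e_\kappa\|_V<1$, and the same $b$ serves for nearby $\kappa$. By Lemma 2.2(c), $e_\kappa be_\kappa$ is invertible in $e_\kappa\mathcal B_Ve_\kappa$, with inverse continuous in $\kappa$. Compactness of $\Sigma$ gives (3.1).

Now let $\beta_j=ab_j\delta_{g_j}a$, where $b_j\in L^1(N)$ and $g_j\in G$. Over $\mathcal B_\Omega$, the product $a\beta_1\cdots\beta_n$ vanishes unless $g_1\cdots g_jV$ meets $V$ for every $j$. In that case $g_1\cdots g_j\in H'\kappa_j$ with $\kappa_j\in\Sigma$. Put $\kappa_0=1$. Then $\kappa_{j-1}g_j\kappa_j^{-1}\in H'$; call its projection $t_j$.

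Conjugate by the $\kappa_j$ and insert (3.1) between the factors and at both ends. Since $a\mathcal S_V\subset\mathcal S_\Omega$, we obtain
$$\|a\beta_1\cdots\beta_n\|_{\mathcal B_\Omega}\le C\sum_{i_0,\dots,i_n}\|u_1\cdots u_n\|,\tag{3.2}$$
where
$$u_j=e\,z_{\kappa_{j-1},i_{j-1}}\,(\delta_{\kappa_{j-1}}\beta_j\delta_{\kappa_j}^{-1})\,y_{\kappa_j,i_j}\,e\ \in\mathcal C_{t_j}.$$
Here $\|u_j\|\le C\|b_j\|_1$ and $\|u_j\|_V\le C\|\beta_j\|_\Omega$, and $w(t_j)$ is comparable to $w(g_j)$.

For $n=1$ the same expansion gives $\|\beta_1\|_\Omega\le C\sum\|u_1\|_V$. By Lemma 3.2(b), $w(g_1)\|\beta_1\|_\Omega\le C\|b_1\|_1$. This proves the first assertion.

For the second, write $h=h'+h''$ with $h'\in C_c(G)$ and $\|h''\|_1<\varepsilon$. Expand $a(aha)^n$ accordingly, and disintegrate each factor over $Q$. Call $u_j$ *good* if it comes from $h'$. The good factors range over a relatively compact subset of finitely many spaces $\mathcal C_t$.

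Fix $\varepsilon'>0$. Write each good factor as an element of a fixed finite set $\mathcal F$, plus an error of norm at most $\varepsilon'$ in the same $\mathcal C_t$. Multiply out. By Lemma 3.2(a) we may collect equal elements $u\in\mathcal F$ without changing the norm, and then use $\|u^l\|\le C_u(r(u)+\varepsilon')^l$. With Lemma 3.2(b) this gives
$$\|u_1\cdots u_n\|\le C'\prod_{\text{good}}\bigl(w(t_j)\|u_j\|_V+3\varepsilon'\bigr)\prod_{\text{other}}\|u_j\|.$$
The essential point is that $C'=\prod_{u\in\mathcal F}C_u$ occurs only once, whatever $n$ is.

Insert this in (3.2) and integrate. If $\mu$ is the measure of the image of $\operatorname{supp}h'$ in $Q$, we obtain
$$r_{\mathcal E}(aha)\le C\bigl(\|ah'a\|_w+\varepsilon'\mu+\varepsilon\bigr),$$
with $C$ independent of $h$, $\varepsilon$ and $\varepsilon'$. Let $\varepsilon'\to0$ and then $\varepsilon\to0$, using the first assertion. ∎

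### 3.3. Passage to a Hilbert space

Let $\Pi=\operatorname{ind}_N^G\pi$ and $\Pi_\gamma=\Pi\circ\alpha_\gamma^{-1}\simeq\operatorname{ind}_N^G\gamma\pi$. Put $\mathbf\Pi=\bigoplus_{\gamma\in\bar G}\Pi_\gamma$.

For $j\in\mathbb Z^d$, let $1_j$ be multiplication by the indicator function of the preimage of $j+[0,1)^d$. The automorphisms $\alpha_\gamma$ act trivially on $\mathbb R^d$, so the equivalences above respect the $1_j$.

**Proposition 3.4.** *Let $b=a\phi a$ with $\phi\in C_c(G)$, and let $k=bhb$ with $h\in L^1(G)$. Then*
$$r_{\mathcal E}(k)\le\sup_\nu r(\mathbf\Pi(e^\nu k)),$$
*where $\nu$ runs over the homomorphisms $G\to\mathbb R$ with $|\nu|\le\log w$.*

*Proof.* For an operator $T$ put
$$T^{(l)}=\sum_j1_{j+l}T1_j,\qquad |||T|||=\sum_lw(l)\|T^{(l)}\|.$$
By Section 2.4, $|||\mathbf\Pi(h)|||\le C\|h\|_w$ and $\|\phi h\phi\|_w\le C|||\mathbf\Pi(h)|||$ for every $h$. Now
$$k^{n+2}=a\phi\,(ahb)\,k^n\,(bha)\,\phi a.$$
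So Proposition 3.3 gives $r_{\mathcal E}(k)^{n+2}\le C\|k^{n+2}\|_w\le C'|||\mathbf\Pi(k)^n|||$.

The map $T\mapsto(T^{(l)})$ is an isometric homomorphism into an operator-valued algebra $\ell^1(\mathbb Z^d,w)$. By the Bochner–Phillips theorem [BP], the spectrum there is the union of the spectra of the operators $\sum z^lT^{(l)}$, over all $z\in(\mathbb C^\times)^d$ with $|z^l|\le w(l)$. (Translations are central, so they act by scalars on every simple module.)

Write $|z^l|=e^{\nu(l)}$. For $T=\mathbf\Pi(k)$, the operator $\sum z^lT^{(l)}$ is conjugate to $\mathbf\Pi(e^\nu k)$ by the bounded invertible multiplication operator $e^{-\nu}\sum z^j1_j$. ∎

### 3.4. Removing the weight

The failure of (B\*) enters only here. It provides an observable which is shifted by $\nu$ and is essentially bounded on the range of $\mathbf\Pi(aha)$. We then conjugate in the manner of Combes and Thomas.

**Proposition 3.5.** *Suppose that $f([\mathfrak n_D^+,\mathfrak n_D^-])=0$ whenever $D\in\mathfrak d$ and $f(D\mathfrak g)=0$. If $|\nu|\le\log w$ and $k=aha$ with $h\in L^1(G)$, then $r(\mathbf\Pi(e^\nu k))\le\|k\|_*$.*

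*Proof.* *Step 1.* We may regard $\nu$ as a linear form on $\operatorname{pr}\mathfrak g$. Consider the pairing $(\operatorname{pr}B,Y)\mapsto f([B,Y])$, $B\in\mathfrak s(f)$, between $W_0\cap\operatorname{pr}\mathfrak g$ and $\mathfrak g(f)$.

Suppose that $\operatorname{pr}B$ is orthogonal to $\mathfrak g(f)$. The forms on $\mathfrak g$ which vanish on $\mathfrak g(f)$ are exactly the $f([Z,\cdot])$, $Z\in\mathfrak n$. After subtracting such a $Z$, which necessarily lies in $\mathfrak n(f)$, we may assume $f([B,\mathfrak g])=0$. By (2.1), the hypothesis and Lemma 3.2(c), $w(\operatorname{pr}B)=1$. Hence $\nu(B)=0$.

By linear algebra there are therefore $Y\in\mathfrak g(f)$ and an extension of $\nu$ to $W$ such that
$$\nu(B)=f([B,Y])\qquad\text{for all }B\in\mathfrak s(f).$$
In particular $\nu(Y)=f([Y_s,Y])=0$.

*Step 2.* Choose the $U_{\exp\tau Y}$ so that they form a continuous one-parameter group. On the space of $\Pi$ define unitary operators
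$$e^{i\tau y}\xi(g)=e^{i\tau\nu(g)}U_{\exp\tau Y}\,\xi(g\exp\tau Y),\qquad \mathcal U_s\xi(g)=U_s\,\xi(\alpha_s^{-1}g)\quad(s\in H).$$
The first formula defines a self-adjoint operator $y$. The operator $\mathcal U_s$ commutes with each $1_j$ and implements $\alpha_s$ on $\Pi$. By (2.3), $\mathcal U_se^{i\tau y}\mathcal U_s^{-1}=c(s,\exp\tau Y)e^{i\tau y}$. Using Lemma 2.1 we obtain
$$\Pi(g)\,y\,\Pi(g)^{-1}=y-\nu(g),\qquad\mathcal U_s\,y\,\mathcal U_s^{-1}=y-\nu(s).\tag{3.3}$$

Put $y_\gamma=y+\nu(\gamma)$ and $\mathbf y=\bigoplus y_\gamma$. We claim that
$$\|1_{\{|\mathbf y|\ge R\}}\,\mathbf\Pi(k)\|\to0\qquad(R\to\infty).\tag{3.4}$$
We may assume $h\in C_c(G)$. Let $g_j\in G$ lie over $j\in\mathbb Z^d\subset Q$. If $\Pi_\gamma(k)1_j\ne0$, then $\Pi_\gamma(a)1_j\ne0$, so $\gamma g_j\pi$ is within a fixed distance of $V$. Hence $\gamma g_j=\kappa s$, with $s\in H$ and $\kappa$ in a fixed compact set.

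By (3.3), conjugation by $\mathcal U_s\Pi(g_j)^{-1}$ takes $\Pi_\gamma$, $y_\gamma$, $1_j$ to $\Pi_\kappa$, $y_\kappa$, $1_0$. Thus
$$\|(e^{i\tau y_\gamma}-1)\Pi_\gamma(k)1_j\|=\|(e^{i\tau y_\kappa}-1)\Pi_\kappa(k)1_0\|.$$
The operators $\Pi_\kappa(k)1_0$ depend norm continuously on $\kappa$. They are compact, because for functions in $C_c(G)$ the kernel is continuous on $G\times G$, takes values in the compact operators, and has bounded propagation. So the right side tends to $0$ with $\tau$, uniformly in $\kappa$.

For $|\tau|\le1$, the operator $(e^{i\tau\mathbf y}-1)\mathbf\Pi(k)$ has a bounded number of non-zero diagonals. Hence its norm tends to $0$ with $\tau$. Averaging over $|\tau|\le2/R$ gives (3.4).

*Step 3.* Let $\psi_R(y)=\max(-R,\min(y,R))$. By (3.3),
$$T_R(k):=e^{-\psi_R(\mathbf y)}\,\mathbf\Pi(e^\nu k)\,e^{\psi_R(\mathbf y)}=\int_Q\Phi_R(\mathbf y,\nu(q))\,\mathbf\Pi(k_q\delta_{\tilde q})\,dq,$$
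where $\Phi_R(y,t)=\exp(t-\psi_R(y)+\psi_R(y-t))$. This function is at most $e^{|t|}$ and equals $1$ if $|y|+|t|\le R$. It is locally Lipschitz in $t$, uniformly in $y$ and $R$. In particular $\|T_R(k)\|\le\|k\|_w\le C\|h\|_1$.

We claim that $T_R(k)\to\mathbf\Pi(k)$ in norm. By the last bound we may assume $h\in C_c(G)$. Use a partition of unity to split $h$ into finitely many pieces, on each of which $\nu$ varies by at most $\varepsilon$. Replacing $\nu(q)$ by a constant on each piece changes $T_R(k)$ by $O(\varepsilon)$, uniformly in $R$. After this change, (3.4) gives convergence for each piece. This proves the claim.

Finally, $r(\mathbf\Pi(e^\nu k))=r(T_R(k))\le\|T_R(k)\|$ for every $R$. ∎

### 3.5. Sufficiency of the criterion

Let $G$ satisfy condition 3 of Theorem 1.1. Suppose that some $h_0=h_0^*\in L^1(G)$ has non-real spectrum. Then $z-h_0$ fails to be left invertible for some $z\notin\mathbb R$. So $z$ is an eigenvalue of $h_0$ on a simple module $\mathcal E$.

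Regard $\mathcal E$ as a simple $L^1(\tilde G)$-module. If $n\in N$ maps to $1\in G$, then $(\delta_n-1)\mathcal S\subset I$, so $\pi(n)=1$. Hence $f$ is integral, and Proposition 3.5 applies.

Since $\pi(a^4)\ne0$, we have $a^4\notin I$. Taking $\phi$ from an approximate identity, we find $b=a\phi a$ and $\xi\in\mathcal E$ with $b^2\xi\ne0$.

Let $hv=\zeta v$ with $h\in L^1(\tilde G)$ and $v\ne0$. By simplicity there are $h_1,h_2\in L^1(\tilde G)$ with $h_1b^2\xi=v$ and $h_2v=\xi$. Then $b\xi$ is an eigenvector of $bh_2h^nh_1b$ with eigenvalue $\zeta^n$. Propositions 3.4 and 3.5 give $|\zeta|^n\le C\|h\|_*^n$, so $|\zeta|\le\|h\|_*$.

Apply this to $e^{it\tilde h_0}-1$, where $\tilde h_0$ is a self-adjoint lift of $h_0$. We get $|e^{itz}-1|\le2$ for all real $t$, a contradiction. Thus $G$ is symmetric. ∎

## 4. The non-symmetric case

In Sections 4.1–4.3 we assume that $\mathfrak g/\mathfrak r$ is compact and that $(D,f)$ satisfies (B\*). We fix $p\in(1,\infty)$, $p\ne2$.

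By (2.1), $D=\operatorname{ad}B_0$ with $B_0\in A_s+\mathfrak n$ for some $A\in\mathfrak r$, and $B_0\in\mathfrak s(f)$. The kernel of $N\to N'$ is central in $\tilde G$, hence fixed by $\bar G$. So $\bar G$ acts on $N'$, and all representations in $\Omega$ factor through $N'$.

### 4.1. Exponential decay

The mixed norms used here are adapted from [HLM].

**Lemma 4.1.** *There is a linear form $\nu$ on $W$ which descends to a homomorphism $G\to\mathbb R$, satisfies $\nu(B_0)\ne0$, and has the following property. Let $a=a_1a_0a_1$, where $a_1\in C_c^\infty(N)$, and $a_0\in\mathcal S$ vanishes on $\Omega$ outside a compact set. Then*
$$e^{\theta\nu(g)}\|a\,b\,\alpha_g(a)\|_\Omega\le C_a\|b\|_{p\to p}\qquad(g\in G,\ b\in L^1(N'),\ 0\le\theta\le1).$$

*Proof.* By (B\*), $D$ is not nilpotent on $\mathfrak n/\mathfrak n(f)$. Since $\mathfrak p/\mathfrak n(f)$ is dual to $\mathfrak n/\mathfrak p$, it is not nilpotent on $\mathfrak n/\mathfrak p$ either. So $D$ has non-zero trace on $\mathfrak n/\mathfrak p'$ for one of the subalgebras $\mathfrak p'=\mathfrak p+\mathfrak n_j$. Put
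$$\nu(B)=(\tfrac12-\tfrac1p)\operatorname{tr}(\operatorname{ad}B|_{\mathfrak n/\mathfrak p'}),\qquad B\in\mathfrak s(f).$$
This is a combination of weights of $\mathfrak s$ on $\mathfrak n$. On each irreducible $\bar G$-subquotient of $\mathfrak n$, the group $S$ acts by scalars. So every such weight is a multiple of $\log|\det\operatorname{Ad}|$ on a subquotient. This extends $\nu$ as required.

Inducing in stages through $P'=\exp\mathfrak p'$, we identify $\mathcal H$ with $L^2(N/P';L^2(P'/P))$. Let
$$\mathcal X=L^p(N/P';L^2(P'/P)).$$
Then $\pi$ is isometric on $\mathcal X$, and by (2.2), $U_s^{-1}$ has norm $e^{\nu(s)}$ on $\mathcal X$ for $s\in H$. By (F3), $\hat b(\gamma)$ has norm at most $C\|b\|_{p\to p}$ both on $\mathcal X$ and on $\mathcal H$. The bound on $\mathcal H$ is the case $\theta=0$.

For $\theta=1$ we must estimate $\hat a(\gamma)\hat b(\gamma)\hat a(g^{-1}\gamma)$. If this is non-zero, we may assume that $\gamma$ lies in a fixed compact set. Likewise $g^{-1}\gamma=\kappa s$, with $s\in H$ and $\kappa$ in a fixed compact set. Then $\nu(s)=-\nu(g)+O(1)$, and by (2.4) the norm in question is
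$$\|\hat a(\gamma)\,\hat b(\gamma)\,U_s^{-1}\,\hat a(\kappa)\|.$$
In Malcev coordinates $\hat a_1(\kappa)$ has a Schwartz kernel, depending continuously on $\kappa$ [CG, Section 4.2]. Hence $\hat a(\kappa):\mathcal H\to\mathcal X$ and $\hat a(\gamma):\mathcal X\to\mathcal H$ are uniformly bounded. This proves the case $\theta=1$, and the remaining cases follow from these two. ∎

Replacing $D$ by $-D$ if necessary, we assume $\nu(B_0)>0$.

### 4.2. Asymptotically central unitaries

Choose an irreducible representation $\rho$ of $G$ which is weakly contained in $\operatorname{ind}_{N'}^G\pi$ and satisfies $\rho(\mathcal J)\ne0$. By irreducibility $\rho$ is non-degenerate on $\mathcal J$, so it extends to the multipliers of $\mathcal J$. By (F2), the closed ideal spanned by $\rho(\mathcal J)\rho(C^*(G))$ contains a projection $e\ne0$.

**Lemma 4.2.** *There are $g_j\in G$ and unitary multipliers $v_j$ of $\mathcal J$ such that $\nu(g_j)\to+\infty$, and such that the unitaries $u_j=\rho(v_j)^{-1}\rho(g_j)$ satisfy $\|u_je-eu_j\|\to0$.*

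*Proof.* Let $s\in H$, and let $\chi$ be a unitary character of $\bar G/N$ extending $c(s,\cdot)$. By (2.3), the strongly continuous function
$$v(\gamma)=\chi(\gamma)\,\pi(\gamma^{-1}s\gamma s^{-1})\,U_s$$
satisfies (2.4). It is therefore a unitary multiplier of $\mathcal J$. For $g\in\tilde G$ and $n=g\,\alpha_s(g)^{-1}\in N$, we have $v(g^{-1}\gamma)=\chi(g)^{-1}\pi(\gamma^{-1}n\gamma)v(\gamma)$. This says that $\alpha_gv=\chi(g)^{-1}\delta_nv$. Hence
$$\rho(v)\rho(g)\rho(v)^{-1}=\chi(g)\,\rho(\alpha_sg).\tag{4.1}$$

The form $\mu=-f([B_0,\cdot])$ on $\bar{\mathfrak g}$ vanishes on $\mathfrak g$, and so on $\mathfrak n+[\bar{\mathfrak g},\bar{\mathfrak g}]$. By Lemma 2.1 it also vanishes on $\mathfrak k_0$. The characters of $K$ which are trivial on $K_0$ correspond to a full lattice in the space of forms on $\mathfrak k$ vanishing on $\mathfrak k_0+[\mathfrak k,\mathfrak k]$.

By recurrence in compact groups, there are $t_j\to+\infty$ such that $\exp t_jA_e\to1$ and the distance from $t_j\mu|_{\mathfrak k}$ to this lattice tends to $0$. Put $s_j=\exp t_jB_0$. Define a character $\chi_j$ of $K\times W$ by the nearest lattice point on $K$, and by $e^{it_j\mu}$ on $W$.

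By Lemma 2.1, $\chi_j$ extends $c(s_j,\cdot)$. Its differential is $it_j\mu+o(1)$. Since $\mu(\mathfrak g)=0$, it follows that $\chi_j\to1$ locally uniformly on $\tilde G$.

Let $v_j$ be the multiplier belonging to $s_j$ and $\chi_j$. Choose $g_j\in N\exp t_jA\subset\tilde G$ with image $s_j\exp t_jA_e$ in $\bar G$. By (4.1),
$$u_j\rho(g)u_j^{-1}=\chi_j(g)^{-1}\rho(\alpha_{\exp t_jA_e}\,g).$$
So $u_j\rho(h)u_j^{-1}\to\rho(h)$ in norm for every $h\in L^1(\tilde G)$, and hence $u_jeu_j^{-1}\to e$. Finally, $\nu(g_j)=t_j\nu(B_0)\to+\infty$. ∎

### 4.3. A stable lower bound

Fix a word length on $Q$ and $l_0$ with $|\nu(q)|\le(l_0-1)|q|$. Let $\mathcal L=L^1(G,e^{l_0|gN'|})$. For $0<\theta\le1$, define a $*$-algebra norm on $M_n(\mathcal L)$ by
$$\|T\|_\theta=\sup_{|\vartheta|\le\theta}\|e^{\vartheta\nu}T\|_{2\to2}.$$

**Proposition 4.3.** *There are $h=h^*\in\mathcal L$ and $\theta,\delta>0$ with the following property. If $E\ne0$ is an orthogonal projection in $M_n(\mathbb C)$, and $T\in M_n(\mathcal L)$ satisfies $\|T-h^2\otimes E\|_\theta<\delta$, then $r_p(T)>\|T\|_{2\to2}$.*

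*Proof.* Let $\varepsilon$ be a small absolute constant, and put $\rho_\theta=e^{\theta\nu}\rho$. Using an approximate unit of $\mathcal J$, choose $a=a^*$ as in Lemma 4.1 and $\phi=\phi^*\in C_c(G)$ so that $k=a\phi a$ satisfies $\|\rho(k)-e\|<\varepsilon$. Fix $\theta>0$ so small that also $\|\rho_\theta(k)-e\|<\varepsilon$.

In the same way choose $b_j\in L^1(N)$ with $\|b_j\|_*\le2$ and $\|e\rho(b_j)-e\rho(v_j)^{-1}\|<\varepsilon$. Put
$$h_j=k\,b_j\delta_{g_j}k,\qquad h=h_j+h_j^*,\qquad\Lambda=e^{\theta\nu(g_j)}.$$
Then $\|h\|_{2\to2}\le4\|k\|_1^2$, while
$$\Lambda^{-1}\rho_\theta(h)=eu_je+O(\varepsilon)+O(\Lambda^{-2}).$$
Fix $j$ so large that $\Lambda^{-2}<\varepsilon$, $\ \frac34\Lambda^2>16\|k\|_1^4+1$, and $\|u_je-eu_j\|<\varepsilon$. Take $\delta=\varepsilon$. Then $\|T\|_{2\to2}<\frac34\Lambda^2$.

As $G$ is amenable, $\|\rho_\theta(\cdot)\|\le\|\cdot\|_\theta$. So $T_\theta=\Lambda^{-2}\rho_\theta(T)$ is within $O(\varepsilon)$ of an operator which is unitary on the range of $e\otimes E$ and zero on its orthogonal complement.

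The spectrum of $T_\theta$ therefore lies within $O(\varepsilon)$ of the union of $\{0\}$ and the unit circle. The Riesz projection $\mathcal R$ of the outer part is within $O(\varepsilon)$ of $e\otimes E$, and hence of $\rho_\theta(k)\otimes E$. It follows that
$$\Lambda^{-2m}\|\rho_\theta(kT^mk)\|\ge\tfrac12\|T_\theta^m\mathcal R\|-C\|T_\theta^m(1-\mathcal R)\|\ge\tfrac12(\tfrac34)^m-O(2^{-m}).\tag{4.2}$$

On the other hand, $kT^mk=aFa$ with $F=\phi(aT^ma)\phi$. Apply (2.5) entrywise, with $\tau$ the regular representation on $L^p(N')$. This gives $\|F_q\|_{p\to p}\le C\|T^m\|_{p\to p}$.

Now integrate over $Q$. We use Lemma 4.1 for $|q|\le lm$ and the norm of $\mathcal L$ elsewhere. If $d$ is the degree of growth of $Q$, we get
$$\|\rho_\theta(kT^mk)\|\le C(lm)^d\|T^m\|_{p\to p}+Ce^{-lm}\|T\|_{\mathcal L}^m.$$
For large fixed $l$ the last term is bounded. Comparison with (4.2) yields $r_p(T)\ge\frac34\Lambda^2$. ∎

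### 4.4. Proof of Theorem 1.1

We need a variant of the spectral interpolation of [SW].

**Lemma 4.4.** *Let $T=T^*\in M_n(L^1(G))$ and $\sigma_p(T)\subset\mathbb R$. Then $r_{p_1}(T)\le\|T\|_{2\to2}$ for every $p_1$ strictly between $p$ and $2$.*

*Proof.* Suppose that $z\in\sigma_{p_1}(T)\setminus\sigma_2(T)$. Polynomials are dense in the continuous functions on the union of $\{z\}$ and a real interval. So there is a polynomial $\Phi$ with $|\Phi(z)|\ge\frac12$, with $|\Phi|\le2$ on $\sigma_p(T)$, and with $|\Phi|\le\varepsilon$ on $\sigma_2(T)$.

The Riesz–Thorin theorem, applied to the powers of $\Phi(T)$, gives $\frac12\le2^{1-\vartheta}\varepsilon^\vartheta$ for a fixed $\vartheta>0$. This is false for small $\varepsilon$. ∎

Clearly condition 1 implies condition 2, and Section 3.5 shows that 3 implies 1. Suppose that condition 3 fails.

If $\mathfrak g/\mathfrak r$ is compact, then (B\*) holds. Apply Proposition 4.3 with an exponent strictly between $p$ and $2$, and with $T=T^*\in C_c^\infty(G)$ close to $h^2$. By Lemma 4.4, $\sigma_p(T)\not\subset\mathbb R$.

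Otherwise $G$ has a non-compact semisimple quotient $G_1$ with trivial centre and amenable kernel. Let $0\ne h_1=h_1^*\in C_c^\infty(G_1)$ be bi-invariant under a maximal compact subgroup. The spherical functions with parameter near the unitary axis lie in $L^{\max(p,p')}$, and are eigenfunctions of $h_1$. The eigenvalue is a non-constant holomorphic function of the parameter. Using duality if $p<2$, we conclude that $\sigma_p(h_1)\not\subset\mathbb R$.

Lift $h_1$ to $h=h^*\in C_c^\infty(G)$. By (F3), $r_p(\Phi(h_1))\le r_p(\Phi(h))$ for all polynomials $\Phi$. Compact subsets of $\mathbb R$ are polynomially convex, so $\sigma_p(h)\not\subset\mathbb R$.

In both cases condition 2 fails. ∎

## 5. Laplacians of holomorphic type

### 5.1. Approximation by inverses of matrix Laplacians

We keep the notation of Section 4.3. Let $(X_j)$ be a basis of $\mathfrak g$ and $\Delta=-\sum X_j^2$. The construction below is a version of the linearization trick for noncommutative polynomials, familiar from the work of Haagerup–Thorbjørnsen and Pisier.

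**Proposition 5.1.** *Let $h=h^*\in\mathcal L$ and $\delta>0$. There are a positive invertible operator*
$$L_0=\Delta\otimes1+\sum_jA_jX_j+A_0\qquad(A_j,A_0\in M_n(\mathbb C)),$$
*a number $c_0>0$ and an orthogonal projection $E\ne0$, such that $L_0^{-1}\in M_n(\mathcal L)$ and $\|c_0L_0^{-1}-h^2\otimes E\|_\theta<\delta$.*

*Proof.* Choose anticommuting Hermitian involutions $\Gamma_j\in M_s(\mathbb C)$, each with both eigenvalues $\pm1$. The operator $\mathsf D=\sum\Gamma_jX_j$ is essentially skew-adjoint, and $-\mathsf D^2-\Delta$ has order at most one.

The Gaussian bounds for the heat kernel and its first derivatives [R, Chapter III] give
$$\|e^{-t\Delta}\|_{\mathcal L}+\sqrt t\,\|X_je^{-t\Delta}\|_{\mathcal L}\le Ce^{Ct}.$$
Hence $\|X_j(\mu^2+\Delta)^{-1}\|_{\mathcal L}=O(1/\mu)$. A Neumann series then shows that, for large $\mu$,
$$R_\mu:=(\mu+\mathsf D)^{-1}=(\mu-\mathsf D)(\mu^2-\mathsf D^2)^{-1}\in M_s(\mathcal L).$$
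Twisting by $e^{\vartheta\nu}$ adds a bounded matrix to $\mathsf D$, so $\|R_\mu\|_\theta\le(\mu-C)^{-1}$.

Let $\mathcal A$ be the completion of $M_s(\mathcal L)$ for $\|\cdot\|_\theta$. Let $\mathcal A_0$ be the closed span of the *words*
$$B_0R_{\mu_1}B_1\cdots R_{\mu_l}B_l,\qquad l\ge1,\quad B_i\in M_s(\mathbb C).$$
We claim that $\mathcal A_0=\mathcal A$.

For $x\in M_s(C_c^\infty(G))$ we have $\mu R_\mu x=x-\mu^{-1}\mathsf Dx+O(\mu^{-2})$, and similarly on the right. So $\mu R_\mu$ is a bounded approximate unit. Since $\mathsf D+\Gamma_j\mathsf D\Gamma_j=2\Gamma_jX_j$, the usual telescoping argument gives, with $\mu=2m/t$,
$$(\mu^2\,\Gamma_jR_\mu\Gamma_jR_\mu)^m\,x\longrightarrow e^{-t\Gamma_jX_j}x\qquad(m\to\infty).$$
The products are uniformly bounded, so this holds for all $x\in\mathcal A$.

On the two eigenspaces of $\Gamma_j$, the operator $e^{-t\Gamma_jX_j}$ is translation by $\exp(\mp tX_j)$. Multiplying by constant matrices, we see that $\mathcal A_0$ is invariant under left translations. It is thus a closed left ideal containing an approximate unit, and the claim follows.

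So $h\otimes1$ can be approximated by an element $x=R_\mu(\sum_i\mathsf w_i)R_\mu$, where the $\mathsf w_i$ are finitely many words. Form a directed graph with a source, a sink, and one path between them for each word. Label the source and sink by $\mu$. Reading the word from right to left, label the inner vertices of its path by the $\mu_i$ and the edges by the $B_i$.

Multiply the first and last edge of every path by $t$, and let $\mathsf N_t$ be the resulting nilpotent block matrix. Put
$$\mathsf A=\operatorname{diag}(\mu_v+\mathsf D)-\mathsf N_t,$$
where $v$ runs over the vertices. The entries of $\mathsf A^{-1}$ are finite sums over paths. The entry from source to sink is $t^2x$, and all others are $O(t)$ in $M_s(\mathcal L)$.

The operator $L_0=\mathsf A^*\mathsf A$ has the required form. As $t\to\infty$, the matrix $t^{-4}L_0^{-1}$ tends to the matrix with $xx^*$ in the diagonal block of the sink and zeros elsewhere. Let $E$ be the projection onto this block. ∎

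### 5.2. From non-real spectrum to holomorphic type

**Proposition 5.2.** *For each $p\ne2$ there is $p_1$ strictly between $p$ and $2$ with the following property. If $L$ is a sub-Laplacian on a connected Lie group $G'$ and $\sigma_{p_1}(L)\not\subset\mathbb R$, then $L-\partial_x^2$ on $G'\times\mathbb R$ is of holomorphic $L^p$-type.*

*Proof.* Moving $p$ towards $2$ enlarges the space of multipliers, so we may assume $|2/p-1|<1/4$. By Stein's interpolation theorem, $e^{-zL}$ is then a contraction on $L^p$ for $|\arg z|\le3\pi/8$. Hence there is an absolute constant $C_0\ge1$ such that, for $x_0>0$ and $\zeta=(1+i)x_0$,
$$\|(L+t-\zeta)^{-1}\|_{p\to p}\le C_0/(x_0+t),\qquad t\ge0.$$

Let $F$ be a continuous $L^p$-multiplier for $L-\partial_x^2$ which vanishes at infinity. By (F3), applied to the characters of $\mathbb R$, the operators $F(L+t)$, $t\ge0$, are uniformly bounded on $L^p$. For $k\ge1$ put
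$$F_k(y)=\int_0^y\frac{F(x)\,dx}{(x-\zeta)^{k+1}},\qquad m_k=F_k(\infty),\qquad\Psi_k(y)=F_k(y)(1+y/x_0)^{-k}.$$
Then
$$m_k=F_k(L)+\int_0^\infty F(L+t)\,(L+t-\zeta)^{-k-1}\,dt.\tag{5.1}$$

Since $|F_k|\le Cx_0^{-k}$, formula (5.1) gives $\|\Psi_k(L)\|_{p\to p}\le C(C_0/x_0)^k$. Treating $y\le x_0/2$ and $y\ge x_0/2$ separately gives $\|\Psi_k\|_\infty\le C(1.1\,x_0)^{-k}$. So we can fix $p_1$ close to $2$, depending only on $p$, such that
$$\|\Psi_k(L)\|_{p_1\to p_1}\le C(1.05\,x_0)^{-k}.$$
By interpolation, $t\mapsto F(L+t)$ is norm continuous on $L^{p_1}$.

As $L$ is a real operator, there is $z\in\sigma_{p_1}(L)$ with $\operatorname{Im}z=-\beta<0$. The resolvents used above, $(1+L)^{-1}$ and the $F(L+t)$ generate a commutative unital Banach algebra on $L^{p_1}$. It has a character taking $(1+L)^{-1}$ to $(1+z)^{-1}$, and hence each resolvent to its value at $z$. Applying this character to (5.1), we get
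$$|m_k|\le C\,|1+z/x_0|^k(1.05\,x_0)^{-k}+C(x_0+\beta)^{-k}.$$
Fix $x_0>\max(50|z|,\inf\sigma_2(L))$. Then $\limsup|m_k|^{1/k}\le1/x_1$ for some $x_1>x_0$ independent of $F$.

The $m_k$ are the Taylor coefficients at $\zeta$ of the Cauchy transform
$$\int_0^\infty F(x)\bigl((x-\,\cdot\,)^{-1}-(x+1)^{-1}\bigr)\,dx.$$
So this transform continues from the upper half-plane to the disc of radius $x_1$ about $\zeta$, which contains $x_0$. The same argument for the multiplier $\bar F$ continues it from the lower half-plane.

The jump across the real axis is $2\pi iF$. Hence $F$ extends holomorphically to a fixed neighbourhood of $x_0$, and $x_0$ is an interior point of $\sigma_2(L-\partial_x^2)$. ∎

### 5.3. Proof of Theorem 1.2

The radical of $\mathfrak u(n)\oplus\mathbb R$ is central. So if $G$ satisfies condition 3 of Theorem 1.1, then so does $G\times U(n)\times\mathbb R$. This product is then symmetric, and has no sub-Laplacian of holomorphic type.

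Let $G$ be non-symmetric. If $\mathfrak g/\mathfrak r$ is not compact, then [LMS, Theorem 1.2], quoted in the introduction, applies to every sub-Laplacian on the product.

Otherwise (B\*) holds. Take $p_1$ from Proposition 5.2, and apply Proposition 4.3 with an exponent strictly between $p_1$ and $2$. Proposition 5.1 and Lemma 4.4 give an operator $L_0$ with $\sigma_{p_1}(L_0^{-1})\not\subset\mathbb R$.

Since $L_0$ is self-adjoint, the $A_j$ with $j\ge1$ lie in $\mathfrak u(n)$, and $A_0$ is Hermitian. For large $c_1$ put
$$Y_0=i\Bigl(A_0+\tfrac14\sum_{j\geq1} A_j^2+c_1\Bigr)^{1/2}\in\mathfrak u(n).$$
Let $Y_1,\dots,Y_{n^2}$ be an orthonormal basis of $\mathfrak u(n)$. Then
$$L=-\sum_{j\geq1}\bigl(X_j-\tfrac12A_j\bigr)^2-\sum_{i=0}^{n^2}Y_i^2$$
is a Laplacian on $G\times U(n)$.

Embed the standard representation $\mathbb C^n$ in the left regular representation of $U(n)$. Then $L^{p_1}(G)\otimes\mathbb C^n$ is the range of a bounded projection commuting with $L$. On this range $L$ acts as $L_0+c_2$, with $c_2>0$. So $(1+L)^{-1}$ restricts to a real Möbius transform of $L_0^{-1}$, and therefore $\sigma_{p_1}(L)\not\subset\mathbb R$.

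By Proposition 5.2, $L-\partial_x^2$ is of holomorphic $L^p$-type. ∎

## 6. Proof of Theorem 1.3

Let $\mathfrak g=\langle A,B_1,B_2,X,Y,Z\rangle\oplus\mathbb C\varepsilon_1\oplus\mathbb C\varepsilon_2$. Put $c_1=1$ and $c_2=\sqrt2$. The non-zero brackets are
$$[A,X]=X,\quad[A,Y]=-Y,\quad[X,Y]=Z,\quad[A,B_j]=c_jZ,\quad[B_j,z\varepsilon_j]=iz\varepsilon_j.$$
Let $G$ be the corresponding simply connected group.

The derivation $D=\operatorname{ad}(A+\varepsilon_1+\varepsilon_2)$ lies in $\mathfrak d$. Its image is spanned by $X$, $Y$ and the two vectors $c_jZ-i\varepsilon_j$. So the image does not contain $Z=[X,Y]$, and $G$ is non-symmetric by Theorem 1.1.

By Boidol's theorem [B2], a connected group is $*$-regular if each irreducible representation $\rho$ is weakly equivalent to some $\operatorname{ind}_{G_0}^G\tau$, where $G_0$ is a closed subgroup and $G_0/\ker\tau$ has polynomial growth. Let $\nu:G\to\mathbb R$ be the $A$-coordinate. Then $G_0=\ker\nu$ has polynomial growth. Write $d\rho(Z)=i\kappa$.

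Suppose that $\kappa\ne0$. The inner automorphism given by $\exp2\pi B_j$ fixes $\mathfrak g_0$ and sends $A$ to $A-2\pi c_jZ$. Hence $\rho\simeq e^{it\nu}\rho$ for all $t$ in the dense subgroup $2\pi\kappa(\mathbb Z+\sqrt2\,\mathbb Z)$ of $\mathbb R$. So $\rho$ is weakly equivalent to
$$\int_{\mathbb R}^\oplus e^{it\nu}\rho\,dt\simeq\operatorname{ind}_{G_0}^G(\rho|_{G_0}).$$

Suppose that $\kappa=0$. Then $\rho$ factors through the direct product of $\exp\mathbb RA\ltimes\mathbb R^2$ and a group of polynomial growth. An irreducible representation of the first factor is either a character or induced from $\mathbb R^2$. Accordingly, $\rho$ either factors through a group of polynomial growth or is induced from $G_0$.

Thus $G$ is $*$-regular. ∎
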